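\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\rel}{\rightsquigarrow}

\title{An explicit power saving for sets without square differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a set $A\subseteq[N]$ in which no two distinct elements differ by a
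square satisfies $|A|\ll N^{1-1/150000}$. A power saving with an unspecified and
extremely small exponent appeared recently in a manuscript of OpenAI. Our
numerical exponent comes from a transference theorem: a power saving for the same
problem in the rings $\Z/m\Z$ implies one in the integers, and the saving in the
exponent drops by at most an explicit constant factor.
\end{abstract}

\tableofcontents

\section{Introduction}

Let
\[
 D(N)=\max\{|A|:A\subseteq[N],\ A-A\text{ contains no nonzero square}\}.
\]
The purpose of this paper is to prove the Furstenberg--S\'ark\"ozy theorem with a
numerical power saving.

\begin{theorem}[Explicit power saving]\label{thm:main}
We have
\[
 D(N)\ll N^{1-1/150000}.
\]
\end{theorem}

Passing to the largest color class gives the following.

\begin{corollary}[Colorings]
If $[N]$ can be colored with $k$ colors so that no two distinct integers of the
same color differ by a square, then $N\ll k^{150000}$.
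\end{corollary}

The proof reduces the problem to its modular analogue. Let $D^*(m)$ be the size of
the largest subset of $\Z/m\Z$ in which no two distinct elements differ by a square
of $\Z/m\Z$. Clearly $D^*(m)\le D(m)$, so a power saving in the integers gives the
same saving modulo $m$. We prove a converse, up to a constant factor.

\begin{theorem}[Transference]\label{thm:transfer}
Let $0<\beta_0\le1/2$, and suppose that $D^*(m)\ll m^{1-\beta_0}$ for all $m\ge1$.
Then
\[
 D(N)\ll N^{1-\beta_0/800}.
\]
\end{theorem}

Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} proved that $D(N)=o(N)$. After
improvements in \cite{PSS,BM}, Green and Sawhney \cite{GS} obtained
$D(N)\ll N\exp(-c\sqrt{\log N})$. For the larger set of sums of two squares, Fan
and Lott \cite{FL1} used the van der Corput method to get the bound
$N^{7/8+\eps}$. They later showed \cite{FL2} that for squares this method gives
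$N\exp(-c\sqrt{\log N\log\log N})$, and that it can give nothing better apart from
the value of $c$. The strongest earlier bound is $D(N)\ll N^{1-c}$ for some $c>0$,
from a manuscript of OpenAI \cite{OAI}. That argument uses configurations of
$(24!)^{161}$ points, and the manuscript notes that it yields no useful numerical
value of $c$. In the other direction, a construction of Krachun \cite{Kra}, which
develops one of Ruzsa \cite{Ruz}, shows that $D(N)\gg N^{0.7527}$. Thus Theorem
\ref{thm:main} leaves a wide gap, and we do not expect its exponent to be near the
truth.

Our treatment of the large primes owes its plan to \cite{OAI}. We take from that
work the idea of measuring a Fourier lift of $A$ in a norm defined by a reflection
positive measure, and the idea of obtaining positivity by adding degenerate
configurations in several independent directions. The conditional square function
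estimate and the use of a signed weight on the squares also have their models
there. Our measure needs only $72$ points, and we assume no result of \cite{OAI}.
The norm inequalities are instances of the chessboard method \cite{FILS,CL}, and
Lemma \ref{lem:level} is a variant of the arithmetic level-$d$ inequality of
\cite{GS}.

The real obstacle to a numerical exponent is the small primes. Even our measure is
only shown to work for $p>P=2^{2250}$. If one gains a bounded factor each time one
passes to a progression modulo the product of the smaller primes, as in
\cite{OAI}, then the exponent is at best of order $1/P$. We obtain an exponent of
order $1/\log P$. The rank method of Haemers \cite{Hae}, in the form used for the
Sperner capacity of directed graphs \cite{CFGLS,Blo,Alo}, gains a constant factor
at \emph{every} small prime simultaneously. Two new arguments allow us to use this
gain in the integers. The first (Section \ref{sec:small}) upgrades differences that
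are squares modulo $m$, and may vanish at many primes, to nonzero $p$-adic squares
at every small prime. The second (Section \ref{sec:finish}) locates a progression
whose classes modulo powers of the small primes nearly all look alike at the large
primes. The two sets of primes can then be treated separately.

\section{Notation}

The following conventions are in force throughout.

\begin{itemize}[leftmargin=*]
\item We put $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$. The functions
$\mu,\varphi,\tau,\omega$ have their usual meanings, and $c_q$ is the Ramanujan
sum. Unless a measure is named, averages $\E$ and norms $\|\cdot\|_\ell$ on a finite
set refer to the uniform probability measure.

\item A constant $P\ge2^{2250}$ is fixed. A prime is \emph{small} if it is at most
$P$, and \emph{large} otherwise. A positive integer is \emph{rough} if it has no
small prime factor, and \emph{admissible} if it is rough and squarefree.

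\item For an odd prime $p$, we let $\square$ be the set of nonzero squares in
$\F_p$ and $\chi$ the quadratic character. We write $\Z_p$ for the $p$-adic
integers.

\item Weil's bound \cite[Chapter 11]{IK} states that
$|\sum_{y\in\F_p}\chi(f(y))|\le(\deg f-1)\sqrt p$ if the polynomial $f$ has a simple
root. On expanding $\prod_i(1+\chi(\pm(y-y_i)))$, it follows that for distinct
$y_1,\dots,y_j\in\F_p$ and any choice of signs,
\begin{equation}\label{eq:extend}
 \#\{y\in\F_p:\pm(y-y_i)\in\square\text{ for all }i\}\ge2^{-j}p-j\sqrt p-j.
\end{equation}

\item Implied constants may depend on all fixed parameters, including $P$, but not
on $N$, on $A$, or on a variable prime $p$. Factors $n^{o(1)}$ are uniform in the
same sense. We often use that $C^{\omega(q)}=n^{o(1)}$ when $q\le n^{O(1)}$.
\end{itemize}

\section{Defining the measure}\label{sec:measure}

Label the elements of $\Z/6\Z$ by $1,\dots,6$. Write $i\rel j$ if
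$j\in\{i-1,i,i+1\}$, or if $i$ is odd and $j=i+2$, or if $i$ is even and $j=i-2$.
This relation is preserved by the three \emph{reflections} $i\mapsto a-i$ with $a$
odd. Each reflection exchanges two arcs of three consecutive residues, which we
call its \emph{halves}. Put
\[
 \Omega=\Z/6\Z\times\Z/6\Z\times\Z/2\Z,\qquad v_1=(1,1,0),\qquad v_2=(3,3,1),
\]
and write $(i,j,l)\rel(i',j',l')$ if $i\rel i'$ and $j\rel j'$. The set $\Omega$ has
seven reflections, each with two halves: three in each of the first two
coordinates, and $l\mapsto l+1$ in the third.

Let $p$ be a large prime, and set $\lambda=2^8p^{-1/2}$. We give weights to eleven
partitions of $\Z/6\Z$:
\begin{center}
\begin{tabular}{lc}
the discrete partition into singletons & $1$\\
the partition $\mathsf m_s$ into the orbits of a reflection $s$ & $\lambda$\\
the partition $\mathsf t_i$ into $\{i,i+1\}$ and its complement & $2\lambda$\\
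the partition $\mathsf o$ with one block & $8\lambda$
\end{tabular}
\end{center}
The ten nondiscrete partitions have total weight $23\lambda$. On $\Z/2\Z$, the
discrete partition has weight $1$ and the other partition has weight $\lambda$.
We consider the product partitions $\pi=\pi_1\times\pi_2\times\pi_3$ of $\Omega$,
and let $w(\pi)$ be the product of the three weights.

For blocks $B,B'$ of a partition, write $B\rel B'$ if $v\rel v'$ for some $v\in B$
and $v'\in B'$. Draw an edge $B\to B'$ if $B\rel B'$ holds and $B'\rel B$ fails.
This gives a directed graph $\Gamma_\pi$ with no loops and no opposite edges. Writing
$\pi(v)$ for the block of $v$, define measures on $\F_p^\Omega$ by
\[
 \int f\,d\nu_\pi=\E_{y\in\F_p^\pi}\,f\bigl((y_{\pi(v)})_{v\in\Omega}\bigr)
 \prod_{B\to B'}1_\square(y_{B'}-y_B),
 \qquad
 \nu_p=\frac1{z_p}\sum_\pi w(\pi)\nu_\pi,
\]
where $z_p$ makes $\nu_p$ a probability measure. These measures are \emph{affine
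invariant}, by which we mean invariant under $(x_v)\mapsto(ax_v+b)$ for
$a\in\square$ and $b\in\F_p$.

The degenerate terms are there to create positivity. They rarely destroy the edge
from $v_1$ to $v_2$, since that edge survives whenever $\pi_1$ or $\pi_2$ is
discrete. Call a probability measure on $\F_p^\Omega$ \emph{$t$-mixing} if any two
real functions of disjoint sets of coordinates have correlation at most $t$ in
absolute value. Let $\cE$ be the multiplicative function on admissible integers
with $\cE(p)=2^{1045}p^{-3/2}$.

\begin{proposition}\label{prop:measure}
Let $p$ be a large prime.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each reflection $s$ of $\Omega$ with half $H$, the bilinear form
$\int f((x_v)_{v\in H})f'((x_{sv})_{v\in H})\,d\nu_p$ is symmetric and positive
semidefinite.
\item There are an affine invariant measure $\tilde\nu_p\ge0$, supported where
$x_{v_2}-x_{v_1}\in\square$, and a measure $\Delta_p\ge0$ on $\F_p^{36}$ of mass at
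most $\cE(p)$, such that
\[
 \Bigl|\int f(x^0)f'(x^1)\,d(\nu_p-\tilde\nu_p)\Bigr|
 \le\|f\|_{L^2(\Delta_p)}\|f'\|_{L^2(\Delta_p)}
\]
for all real $f,f'$. Here $x^l=(x_{(i,j,l)})_{i,j}$.
\item We have $\nu_p=(1-h_p)\nu_p^0+h_p\nu_p^1$, where $0\le h_p\ll p^{-1/2}$, both
$\nu_p^0$ and $\nu_p^1$ are probability measures under which each $x_v$ is uniform,
and $\nu_p^0$ is $O(p^{-1/2})$-mixing.
\end{enumerate}
\end{proposition}

Given $Q$, let $\X=\prod_{P<p\le Q}\F_p$. For real functions on $\X$, define
\[
 \Lambda\bigl((G_v)_{v\in\Omega}\bigr)=\int\prod_{v\in\Omega}G_v(x_v)\,
 d\Bigl(\bigotimes_p\nu_p\Bigr),
 \qquad
 \|G\|=\Lambda(G,\dots,G)^{1/72},
\]
and define $\tilde\Lambda$ in the same way from the measures $\tilde\nu_p$. The next
lemma is a standard consequence of part (i), and is proved in Appendix
\ref{app:chess}.

\begin{lemma}[The norm]\label{lem:norm}
The function $\|\cdot\|$ is a seminorm, and
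\begin{gather}
 |\Lambda((G_v))|\le\prod_v\|G_v\|,\label{eq:holder}\\
 \|G+G'\|^{72}+\|G-G'\|^{72}\le2^{72}\max(\|G\|,\|G'\|)^{72}.\label{eq:convex}
\end{gather}
It is affine invariant in each prime coordinate, and it does not increase when $G$
is averaged over some of these coordinates. In particular $\|G\|\ge|\E G|$.
\end{lemma}

Both theorems of the introduction follow from the next statement, whose proof
occupies the rest of the paper.

\begin{theorem}\label{thm:tech}
Let $0<\beta_0\le1/2$, and suppose that
\begin{equation}\label{eq:hyp}
 D^*(m^2)\ll(m^2)^{1-\beta_0}\quad\text{whenever all prime factors of $m$ are small.}
\end{equation}
Let $0<\beta<\beta_1:=\beta_0/(1+\beta_0)$, let $0<\gamma\le1/147$, and let $K\ge3$.
Let $g$ be the completely multiplicative function on rough integers with
$g(p)=2^{-15}p^\gamma$. Put $c_0=\beta/K$, and assume that
\begin{equation}\label{eq:params}
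 g(p)^{K-1}>p^{2\beta}\quad(p>P),\qquad (K-1)\gamma>1+2\beta,\qquad
 2\gamma+7c_0<\frac1{72}.
\end{equation}
Then $D(N)\ll N^{1-c}$ for every $c<c_0$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:transfer} assuming
Theorem \ref{thm:tech}]
For $P=2^{2250}$, Proposition \ref{prop:rank} below gives \eqref{eq:hyp} with
$\beta_0=1/962$. Take $\beta=1/965$, $\gamma=1/147$ and $K=150$. The three conditions
in \eqref{eq:params} follow from
\[
 149\Bigl(\frac{2250}{147}-15\Bigr)>45>\frac{4500}{965},\qquad
 \frac{149}{147}>1+\frac2{965},\qquad
 \frac2{147}+\frac7{144750}<\frac1{72}.
\]
Since $c_0=1/144750$, we obtain Theorem \ref{thm:main}.

For Theorem \ref{thm:transfer}, take $\gamma=1/290$ and $K=500$. As $\beta<1/3$, the
last two conditions in \eqref{eq:params} hold, and so does the first when $P$ is
large enough. Since $\beta_1\ge2\beta_0/3$, we may choose $\beta$ with
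$c_0>\beta_0/800$.
\end{proof}

\section{The large primes}\label{sec:large}

This section proves Proposition \ref{prop:measure}. We begin with an operator
estimate.

\begin{lemma}\label{lem:mixing}
Let $|I|+|J|\le72$ and $E\subseteq I\times J$. For any choice of signs, the kernel
\[
 \prod_{(i,j)\in E}1_\square(\pm(x_i-y_j))-2^{-|E|}
\]
has norm at most $\lambda$ as an operator from $L^2(\F_p^J)$ to $L^2(\F_p^I)$.
\end{lemma}

\begin{proof}
Replacing $1_\square$ by $(1+\chi)/2$ alters the kernel only where some $x_i=y_j$.
By Schur's test this costs at most $72^2/p$ in norm. After expanding the product,
it suffices to show that $\prod_{(i,j)\in E'}\chi(x_i-y_j)$ has norm at most
$174p^{-1/2}$ for every nonempty $E'\subseteq E$. If $|E'|=1$, the norm is
$p^{-1/2}$ by the evaluation of Gauss sums.

Otherwise we may assume by symmetry that $E'$ meets at least two elements of $J$.
The operator times its adjoint has kernel
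\[
 \prod_j\E_{y}\,\chi\Bigl(\prod_{i:(i,j)\in E'}(x_i-y)(x_i'-y)\Bigr),
\]
where $j$ runs over the elements met by $E'$. Fix $x$. For all but a proportion
$2\cdot72^2/p$ of the $x'$, the coordinates of $x'$ differ from each other and from
those of $x$. Each factor is then at most $141p^{-1/2}$ in absolute value by Weil's
bound. Schur's test bounds the squared norm by $(141^2+2\cdot72^2)/p<174^2/p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:measure}]
(i) The form is symmetric because $s$ preserves $\rel$ and the weights. Let
$H'=sH$, fix $f$, and put
\[
 q(\pi)=\int f((x_v)_{v\in H})f((x_{sv})_{v\in H})\,d\nu_\pi .
\]
Let $\pi^H$ be the partition which agrees with $\pi$ on $H$ and places $v$ and $sv$
in the same block for every $v$. Note that $q(\pi^H)\ge0$, as its integrand is a
square.

Suppose first that $s$ acts on the first coordinate. We fix $\pi_2,\pi_3$ and omit
them from the notation. By symmetry we may take $s(i)=7-i$ and $H=\{1,2,3\}$. If
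$s'$ denotes either of the other two reflections, then
\[
\begin{array}{c|cccccc}
 \pi&\text{discrete}&\mathsf m_{s'}&\mathsf t_1&\mathsf t_2&\mathsf t_4&\mathsf t_5\\ \hline
 \pi^H&\mathsf m_s&\mathsf t_3&\mathsf t_3&\mathsf t_6&\mathsf o&\mathsf o\\
 \pi^{H'}&\mathsf m_s&\mathsf t_6&\mathsf o&\mathsf o&\mathsf t_6&\mathsf t_3
\end{array}
\]
while $\mathsf m_s,\mathsf t_3,\mathsf t_6,\mathsf o$ are fixed by both operations.
In every case the relation $\rel$ on the blocks of $\pi^H$ is the same as on the
blocks of $\pi$ that meet $H$. Indeed, for the discrete partition and for
$\mathsf m_s$ it holds for all ordered pairs except the one represented by $(3,1)$,
and in the other cases it holds for all pairs. Hence $\Gamma_{\pi^H}$ is the
subgraph of $\Gamma_\pi$ induced on the blocks meeting $H$, and likewise for $H'$.

By the Cauchy--Schwarz inequality, followed by discarding the other edges, we get
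$|q(\pi)|^2\le q(\pi^H)q(\pi^{H'})$. Thus
\[
 |q(\mathsf m_{s'})|\le\tfrac12q(\mathsf t_3)+\tfrac12q(\mathsf t_6),\qquad
 \sum_{i\in\{1,2,4,5\}}|q(\mathsf t_i)|
 \le\tfrac12q(\mathsf t_3)+\tfrac12q(\mathsf t_6)+4q(\mathsf o),
\]
where the second bound uses $ab\le a^2/4+b^2$. If $\pi_1$ is discrete, then every
block lies in one half. Absorbing the edges inside each half into $f$, and applying
Lemma \ref{lem:mixing} to the edges between the halves, we find that
$q(\text{discrete})\ge-\lambda q(\mathsf m_s)$. With our weights these inequalities
sum to $\sum_{\pi_1}w(\pi)q(\pi)\ge0$. The second coordinate is identical. For the
third coordinate, Lemma \ref{lem:mixing} gives $q(\pi)\ge-\lambda q(\pi^H)$ when
$\pi_3$ is discrete, and this is all that is needed.

(ii) The graph of the discrete partition of $\Omega$ has in-degree and out-degree
$2(4^2-3^2)=14$, and so has $1008$ edges. Choosing distinct values $x_v$ one at a
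time and using \eqref{eq:extend}, we see that $z_p\ge2^{-1009}$.

Call $\pi$ exceptional if $\Gamma_\pi$ lacks the edge $\pi(v_1)\to\pi(v_2)$. This
property does not depend on $\pi_3$, and it forces $\pi_1$ and $\pi_2$ to be
nondiscrete. Since $v_1\rel v_2$, the opposite edge is never present. Define
$\tilde\nu_p$ by changing only the exceptional terms of $\nu_p$. Such a term is
multiplied by $2\cdot1_\square(x_{v_2}-x_{v_1})$ if $\pi_3$ is discrete, and is
deleted otherwise.

Fix an exceptional pair $\pi_1,\pi_2$. Let $\Delta$ be the image under $x\mapsto x^0$
of the measure $\nu_\pi$ for which $\pi_3$ has one block; it has mass at most $1$.
Apply Lemma \ref{lem:mixing} with and without the extra edge. Apart from the common
weight of $\pi_1,\pi_2$, the term with $\pi_3$ discrete changes by at most
$3\lambda\|f\|_{L^2(\Delta)}\|f'\|_{L^2(\Delta)}$. The deleted term is at most
$\lambda\|f\|_{L^2(\Delta)}\|f'\|_{L^2(\Delta)}$. Summing over $\pi_1,\pi_2$ with the
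Cauchy--Schwarz inequality proves (ii), with a measure $\Delta_p$ of mass at most
$2^{1009}(23\lambda)^2\cdot4\lambda\le\cE(p)$.

(iii) Let $\nu_p^0$ be uniform on the injective tuples that satisfy all edges of the
discrete partition. The remaining part of $\nu_p$ has mass $O(p^{-1/2})$, and both
parts are translation invariant. For $U\subseteq\Omega$, let $1_U$ be the indicator
of the injective tuples in $\F_p^U$ that satisfy the edges inside $U$. By
\eqref{eq:extend}, the marginal of $\nu_p^0$ on $U$ has density $\asymp1_U$. Let
$V=\Omega\setminus U$. Lemma \ref{lem:mixing}, with Schur's test to handle
coincidences between $U$ and $V$, gives
\[
 \int f(x_U)f'(x_V)\,d\nu_p^0
 =a\,\E(f1_U)\,\E(f'1_V)+O\bigl(p^{-1/2}\|f\|_{L^2(\nu_p^0)}\|f'\|_{L^2(\nu_p^0)}\bigr)
\]
with $a\asymp1$. If $f$ has mean zero under $\nu_p^0$, the case $f'=1$ shows that
$\E(f1_U)\ll p^{-1/2}\|f\|_{L^2(\nu_p^0)}$. The mixing assertion follows.
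\end{proof}

For an admissible $d$ with no prime factor above $Q$, let $G|_{d,x}$ denote the
function on $\X$ obtained from $G$ by setting the coordinates $p\mid d$ equal to
$x$.

\begin{corollary}\label{cor:compare}
For real functions $G_v$ on $\X$,
\[
 |\Lambda((G_v))-\tilde\Lambda((G_v))|
 \le\sum_{d>1}\cE(d)\prod_{v\in\Omega}\max_x\bigl\|G_v|_{d,x}\bigr\|.
\]
\end{corollary}

\begin{proof}
Expand $\bigotimes_p(\nu_p-(\nu_p-\tilde\nu_p))$, and consider the term in which
the difference is taken at the primes dividing $d$. View it as a bilinear form in
functions of $x^0$ and of $x^1$. Its factor at $p\mid d$ has norm at most $1$ on
$L^2(\Delta_p)$, and its factor at $p\nmid d$ is a semi-inner product. Bounds for
bilinear forms on Hilbert spaces multiply under tensor products. The term is
therefore at most $(J_0J_1)^{1/2}$, where $J_l$ is the integral against
$\bigotimes_{p\mid d}\Delta_p$ of a value of $\Lambda$ in which each $G_v|_{d,x_v}$
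with $v=(i,j,l)$ occurs twice. Now apply \eqref{eq:holder}.
\end{proof}

\section{The small primes}\label{sec:small}

We first verify the modular hypothesis needed for Theorem \ref{thm:main}.

\begin{proposition}[Rank bound]\label{prop:rank}
If $P=2^{2250}$, then \eqref{eq:hyp} holds with $\beta_0=1/962$.
\end{proposition}

\begin{proof}
For each odd $p\le P$ we construct a set $V_p\subseteq\F_p$ and a complex
$V_p\times V_p$ matrix $M_p$ such that $M_p(x,x)=1$, such that $M_p(x,x')=0$ unless
$x'-x\in\square\cup\{0\}$, and such that
\begin{equation}\label{eq:rank}
 \operatorname{rank}M_p\le p^{-2\beta_0}|V_p|.
\end{equation}
If $p<2^{270}$, take $V_p=\F_p$. The matrix $M=(1_\square(x'-x))$ has a nonzero
eigenvalue $\zeta$ of multiplicity $(p-1)/2$, by the evaluation of Gauss sums. So
$M_p=\mathrm{Id}-M/\zeta$ has rank at most $(p+1)/2\le2p/3$.

For larger $p$, put $j=6$ if $p<2^{1040}$ and $j=8$ otherwise. Consider the directed
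graph on $(\Z/3\Z)^j$ with an edge from $x$ to $x'$ when
$x'-x\in\{0,1\}^j\setminus\{0\}$. It has no opposite edges, and each vertex has
$2^{j+1}-2$ neighbors. By \eqref{eq:extend} we can embed it in $\F_p$, one vertex
at a time, so that all edges have differences in $\square$. Let $V_p$ be the image,
and let $M_p=(\mathrm{Id}-S)^{\otimes j}$, where $S$ is the cyclic shift on
$\Z/3\Z$. This matrix has rank $(2/3)^j|V_p|$. In the three ranges \eqref{eq:rank}
follows from
\[
 \min\Bigl(\frac1{540},\frac6{2080},\frac8{4500}\Bigr)\log_2\frac32>\frac1{962}.
\]

Now let $A\subseteq\Z/m^2\Z$ have no square differences between distinct elements.
Describe a residue by its digits in base $p$ for each odd $p\mid m$, and in base
$16$ for the prime $2$, where two leading binary digits may be left over. Restrict
each base-$p$ digit in an even position (counting from $0$) to an independent
random translate of $V_p$, and attach $M_p$ to it. To each base-$16$ digit attach
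the identity minus the cyclic shift, which has rank $15$. Fix all other digits at
random.

Consider the tensor product of the attached matrices. If its entry at $(x,x')$ is
nonzero, then at each prime the first differing digit, if there is one, shows that
$x'-x$ is a square. So the elements of $A$ in our random product set index an
identity submatrix, and their number is at most the rank. Averaging over the random
choices and using \eqref{eq:rank} and $15/16<16^{-\beta_0}$, we get
$|A|/m^2\ll m^{-2\beta_0}$.
\end{proof}

From now on we work under the hypotheses of Theorem \ref{thm:tech}. Let $\cS$
consist of the small primes and a symbol $\infty$, which records the order of the
integers as in the construction of \cite{Kra}. Put $X_p=\Z_p$ and $b_p=p^2$, and put
$X_\infty=(0,1]$ and $b_\infty=4$. A \emph{cell of depth $j$} in $X_p$ is a class
modulo $p^{2j}$, and in $X_\infty$ it is an interval $((h-1)4^{-j},h4^{-j}]$.

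For $G\subseteq\cS$ and $y\in\Z_{\ge0}^G$, a cell of depth $y$ in
$X_G=\prod_{v\in G}X_v$ is a product of cells of depths $y_v$. There are
$W_y=\prod_vb_v^{y_v}$ such cells, and we write $W(C)=W_y$ for each of them. An
integer depth $T$ means $(T,\dots,T)$. We write $C\prec C'$ if, for all $x\in C$,
$x'\in C'$ and $v\in G$, the difference $x_v'-x_v$ is a nonzero square. For
$v=\infty$ this means that it is positive. A family of cells is \emph{free} if it
contains no pair $C\prec C'$. Since each $b_v$ is a square, every cell can be
rescaled to $X_G$ without changing the relation $\prec$ among its subcells.

\begin{lemma}\label{lem:local}
Let $\varnothing\ne G\subseteq\cS$ and $0<\beta'<\beta_1$. There is $\kappa>0$ with
the following property. If $\rho$ is a measure on the cells of depth $T$ in $X_G$
whose support is free, and $\rho(C)\le W(C)^{\beta'-1}$ for every cell $C$ of depth
at most $T$, then $\rho(X_G)\ll e^{-\kappa T}$.
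\end{lemma}

\begin{proof}
We use induction on $|G|$. We may assume that $T$ is large, and we call the cells
in the support of $\rho$ atoms. Fix $\beta''\in(\beta',\beta_1)$. Put
$J=\lfloor\eta T\rfloor$ and $T'=\lfloor\eta J\rfloor$, where $\eta>0$ is a small
constant. Let $C_y(a)$ be the cell of depth $y$ containing an atom $a$.

\emph{Choosing a depth.} The atoms with $\rho(C_J(a))<W_J^{-2}$ have total mass at
most $W_J^{-1}$, and we discard them. For each other atom choose $Y$, with
$J\le Y_v\le T$ for all $v$, to maximize $\rho(C_Y(a))W_Y^{1-\beta''}$. Then
$W_Y^{\beta'-\beta''}\ge W_J^{-2}$, so $Y_v\le T/2$ if $\eta$ is small. By maximality,
\begin{equation}\label{eq:forward}
 \rho(C_{Y+z}(a))\le W_z^{\beta''-1}\rho(C_Y(a))\qquad(0\le z_v\le T').
\end{equation}
There are at most $T^{|G|}$ values of $Y$. It is therefore enough to show that the
set $E$ of atoms with a given $Y$ has exponentially small mass.

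\emph{Removing overlaps.} Let $S$ be a nonempty proper subset of $G$. Let $C$ be a
cell of depth $y$, where $y_v=Y_v$ for $v\in S$ and $y_v\le Y_v-2$ for $v\notin S$.
Let $U\prec U'$ be cells of $X_{G\setminus S}$, of depths $y_v+2$, in the projection
of $C$. Let $Z$ be the family of cells $V$ of $X_S$, of depths $Y_v+T'$ and in the
projection of $C$, such that $V\times U$ and $V\times U'$ both contain atoms. Then
$Z$ is free, because $V\prec V'$ would give $V\times U\prec V'\times U'$.

Restrict $\rho/\rho(C)$ to $E\cap C$, project it to $X_S$, and rescale. Summing
\eqref{eq:forward} over the cells of depth $Y$ in $C$ shows that this measure
satisfies the size hypothesis of the lemma, with $\beta''$ and $T'$. By induction,
the atoms of $E\cap C$ that project into $Z$ have mass $\ll e^{-\kappa'T'}\rho(C)$
for some $\kappa'>0$. Remove these atoms from $E$ for every choice of $S,C,U,U'$.
There are $O(1)$ pairs $U,U'$ for each $C$, so the total mass removed is
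$\ll T^{|G|}e^{-\kappa'T'}$.

\emph{Applying the modular bound.} Divide the remaining atoms into $W_{T'+1}$
classes according to the position of $C_{Y+T'}(a)$ inside $C_{Y-1}(a)$. Fix a class.
Two of its atoms that agree in a coordinate $v$ to depth $Y_v-1$ agree there to
depth $Y_v+T'$. Identify the cells of depth $Y$ with pairs
$(h,x)\in[H]\times\Z/m^2\Z$, where $Hm^2=W_Y$ and $H=1$ if $\infty\notin G$. Let
$\mathcal C$ be the set of these cells that meet the class.

We claim that $\mathcal C$ has no distinct elements $(h,x),(h',x')$ such that
$h\le h'$ and $x'-x$ is a square modulo $m^2$. Otherwise take atoms $a,a'$ of the
class in these cells, and let $S\ne G$ be the set of coordinates in which they agree
to depth $Y_v$. For $v\notin S$, the greatest depth $y_v$ to which they agree is at
most $Y_v-2$. If $v=p$, then $x'-x$ is $p^{2y_p}$ times a unit which is a square
modulo $p^4$. It follows that the cells $U,U'$ of $X_{G\setminus S}$ of depths
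$y_v+2$ determined by $a,a'$ satisfy $U\prec U'$. If $S$ is empty, this contradicts
freeness. If not, then $a$ was removed above. This proves the claim.

By the claim, each $x$ occurs with at most one $h$, and \eqref{eq:hyp} applies for
each fixed $h$. Hence
\[
 |\mathcal C|\ll\min\bigl(m^2,\,Hm^{2-2\beta_0}\bigr)
 \le(Hm^2)^{1/(1+\beta_0)}=W_Y^{1-\beta_1}.
\]
The remaining atoms therefore have total mass
$\ll W_{T'+1}W_Y^{\beta'-\beta_1}\ll W_J^{\eta+\beta'-\beta_1}$. This is
exponentially small when $\eta<\beta_1-\beta'$.
\end{proof}

\begin{corollary}[Covering a free family]\label{cor:cover}
Let $0<\beta'<\beta_1$. There is $T$ such that every free family of cells of depth
$T$ in $X_\cS$ is covered by cells $C_j$ of depth at most $T$ with
$\sum_jW(C_j)^{\beta'-1}\le1/4$.
\end{corollary}

\begin{proof}
Choose a maximal subfamily such that the measure $\rho$ giving mass
$W_T^{\beta'-1}$ to each member satisfies $\rho(C)\le W(C)^{\beta'-1}$ for all $C$.
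By maximality, the whole family is covered by the cells with
$\rho(C)\ge\frac12W(C)^{\beta'-1}$. Cells of equal depth are disjoint, so the sum of
$W(C)^{\beta'-1}$ over these cells is at most $2(T+1)^{|\cS|}\rho(X_\cS)$. This tends
to zero by Lemma \ref{lem:local}.
\end{proof}

\section{Fourier lifts}\label{sec:lifts}

Let $n$ be large, and take $Q=n^{1/20}$ in the definition of $\X$. A real function on
$\X$ can be written as $F=\sum_qF_q$, where $q$ is admissible and $F_q$ is the part
of its Fourier expansion with denominator exactly $q$. Thus $F_q$ depends only on
the coordinates $p\mid q$ and has mean zero in each of them. If only $q\le Q$
occur, then for each fixed integer $\ell\ge1$,
\begin{equation}\label{eq:square}
 \|F\|_{2\ell}^2\le n^{o(1)}\Bigl\|\sum_qF_q^2\Bigr\|_\ell.
\end{equation}
This is a form of an inequality of Bourgain \cite{Bou}; see Appendix
\ref{app:square}. Our norm satisfies the same bound with some extra decay.

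\begin{lemma}\label{lem:decay}
If $F=\sum_{Y\le q\le Q}F_q$, then
$\|F\|^2\le n^{o(1)}Y^{-1/72}\|\sum_qF_q^2\|_{36}$.
\end{lemma}

\begin{proof}
Consider families of probability measures $(1-h_p)\nu_p^0+h_p\nu_p^1$ with the
properties in Proposition \ref{prop:measure}(iii). Say that a family has
\emph{width} $k$ if there is a partition of the $72$ indices into parts of size at
most $k$ which are independent under every $\nu_p^0$. Let the \emph{value} of a
family be the integral of $\prod_vF(x_v)$ against its product over $p$. We sample
from this product by first choosing a random set $\cH$ of primes, containing each
$p$ independently with probability $h_p$, and then using $\nu_p^1$ for $p\in\cH$ and
$\nu_p^0$ otherwise.

Split the indices into two sets of size $36$, dividing each part as evenly as
possible. For a $t$-mixing measure with $t\le1$, and functions $f,f'$ of the two
sets of coordinates,
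\[
 \Bigl(\int ff'\Bigr)^2\le q_t(f)q_t(f'),\qquad
 q_t(f)=(1-t)\Bigl(\int f\Bigr)^2+t\int f^2.
\]
Given $\cH$, use this with $t\ll p^{-1/2}$ for $p\notin\cH$ and with $t=1$ for
$p\in\cH$. Take tensor products, and average over $\cH$ by the Cauchy--Schwarz
inequality. The form $q_t$ corresponds to taking two copies of a marginal, which are
independent with probability $1-t$ and equal with probability $t$. Two independent
copies of a $t$-mixing measure are again $t$-mixing, since the conditional
expectation operators are tensor products. Hence the square of the value is at most
the product of the values of two families of width $\lceil k/2\rceil$.

After seven such steps, $\|F\|^{72}$ is bounded by the value of a family of width
$1$. For this family, integrating over the primes outside $\cH$ replaces $F$ by
$\sum_{q\mid\cH}F_q$, where $q\mid\cH$ means that all prime factors of $q$ lie in
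$\cH$. By H\"older's inequality and \eqref{eq:square},
\[
 \|F\|^{72}\le\E_\cH\Bigl\|\sum_{q\mid\cH}F_q\Bigr\|_{72}^{72}
 \le n^{o(1)}\sum_q\mathbb P(q\mid\cH)\,\E\Bigl[F_q^2\Bigl(\sum_{q'}F_{q'}^2\Bigr)^{35}\Bigr].
\]
Finally, $\mathbb P(q\mid\cH)\le n^{o(1)}Y^{-1/2}$.
\end{proof}

A \emph{box} is a set $R=J\cap(a+m^2\Z)$, specified by a half-open real interval $J$
and a residue class to a square modulus. Its \emph{size} is $|R|=|J|/m^2$, which is
within $1$ of its cardinality. Densities in boxes are always taken relative to this
size, so they average exactly under subdivision.

For the rest of the section, let $R$ be a box with $|R|\ge n^{0.85}$ whose modulus has
only small prime factors, and let $B\subseteq R$. For coprime admissible $d,q$, put
\[
 F_q^{d,x}(z)=\frac d{|R|}\sum_{\substack{a\in B\\a\equiv x\ (d)}}c_q(z-a),
 \qquad F_q=F_q^{1,0}.
\]
The \emph{lift} of $B$ is $\sum_{q\le Q}F_q$, and its mean is the density of $B$. The
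formula $c_k(t)=\sum_{f\mid(k,t)}\mu(k/f)f$ shows that, for pairwise coprime $d,k,q$,
\begin{equation}\label{eq:mobius}
 F_{kq}^{d,x}(z)=\sum_{f\mid k}\mu(k/f)F_q^{df,x_f}(z),
 \qquad x_f\equiv x\ (d),\quad x_f\equiv z\ (f).
\end{equation}
We say that $B$ is \emph{$\theta$-regular} if $\theta\ge n^{-c_0}$ and the densities
$F_1^{d,x}$ are at most $\theta g(d)$ for all admissible $d\le Q$ and all $x$. Note
that $1\le g(d)\le d^\gamma$ by \eqref{eq:params}. For such $B$, \eqref{eq:mobius}
gives
\begin{equation}\label{eq:sup}
 |F_q^{d,x}|\le\tau(q)\theta g(dq)\qquad(dq\le Q).
\end{equation}

\begin{lemma}\label{lem:level}
Let $B$ be $\theta$-regular, let $Y\ge1$ and $dY\le Q$, and put
\[
 U^{d,x}_Y=\sum_{q\le Y,\ (q,d)=1}g(q)^{-2}(F_q^{d,x})^2.
\]
Then $\|U_Y^{d,x}\|_\ell\le n^{o(1)}Y^{7c_0}\theta^2g(d)^2$ for each fixed integer
$\ell\ge1$.
\end{lemma}

\begin{proof}
Let $S$ be the maximum of $1$ and the numbers $\E U^{d,x}_{Y'}/(\theta g(d))^2$, taken
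over all $d,x,Y'$ with $1\le Y'\le Y$ and $dY'\le Q$. Let $U=U^{d,x}_{Y'}$ be any of
these functions. If $m$ is admissible and coprime to $d$, group the terms of $U$
according to $k=(q,m)$ and apply \eqref{eq:mobius}. This gives the pointwise bound
\[
 \E[U\mid z\bmod m]\le\sum_{k\mid m}\tau(k)^2g(k)^{-2}\theta^2g(dk)^2S
 \le\tau(m)^3\theta^2g(d)^2S.
\]
Expand $\ell-1$ of the factors of $U^\ell$, and use this bound with $m$ the least
common multiple of their denominators. Induction on $\ell$ yields
\begin{equation}\label{eq:Umoment}
 \|U\|_\ell\le n^{o(1)}\theta^2g(d)^2S.
\end{equation}

It remains to bound $S$. Fix $\ell_0\ge4$, and let $\ell$ be the largest integer with
$\ell\le\ell_0$ and $Y^{5\ell}\le n$. Then $\ell\ge4$, and
$n^{1/\ell}\le n^{1/\ell_0}Y^7$. Put $h=\sum_qg(q)^{-2}F_q^{d,x}$, summed over the
same $q$ as in $U$. Let $R'$ be the part of $R$ congruent to $x$ modulo $d$, and put
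$|R'|=|R|/d\ge n^{4/5}$. Parseval's identity and H\"older's inequality give
\[
 \E U=\frac1{|R'|}\sum_{a\in B\cap R'}h(a)
 \le(\theta g(d))^{1-1/(2\ell)}\Bigl(\frac1{|R'|}\sum_{a\in R'}h(a)^{2\ell}\Bigr)^{1/(2\ell)}.
\]
The function $h^{2\ell}$ is a sum of at most $Y^{2\ell}$ terms. Each has a rough
period at most $Y^{2\ell}$ which is coprime to $d$, and each is bounded by
$n^{o(1)}(\theta g(d))^{2\ell}$ because of \eqref{eq:sup}. As $Y^{4\ell}\le|R'|$, the
last average is at most $\|h\|_{2\ell}^{2\ell}+n^{o(1)}(\theta g(d))^{2\ell}$. By
\eqref{eq:square} and \eqref{eq:Umoment}, we have
$\|h\|_{2\ell}\le n^{o(1)}\theta g(d)S^{1/2}$. Taking the maximum over $d,x,Y'$, we
conclude that $S\le n^{c_0/(2\ell)+o(1)}S^{1/2}$. Therefore
$S\le n^{c_0/\ell_0+o(1)}Y^{7c_0}$, and $\ell_0$ is arbitrary.
\end{proof}

\begin{proposition}[Norm of a regular lift]\label{prop:lift}
There is $\eta>0$ for which the following holds. Let $B$ be $\theta$-regular, let $d$
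be admissible with no prime factor above $Q$, and let $\cQ$ be a set of admissible
$q\le Q$ satisfying $q/(q,d)\ge Y\ge1$. Then for all $x$,
\[
 \Bigl\|\Bigl(\sum_{q\in\cQ}F_q\Bigr)\Big|_{d,x}\Bigr\|
 \le n^{o(1)}3^{\omega(d)}\theta g(d)Y^{-\eta}.
\]
\end{proposition}

\begin{proof}
Put $2\eta=1/72-2\gamma-7c_0>0$. By \eqref{eq:mobius}, our function is a signed sum
of at most $3^{\omega(d)}$ functions $\sum_qF_q^{f,x}$, where $f\mid d$ and $q$ runs
over some integers in $[Y,Q/f]$ coprime to $d$. On a dyadic range $Z\le q<2Z$ we
have $g(q)^2\ll Z^{2\gamma}$. Lemmas \ref{lem:decay} and \ref{lem:level} therefore
bound the norm of this part by $n^{o(1)}\theta g(f)Z^{-\eta}$. Now sum over $Z$.
\end{proof}

\section{Major and minor arcs}\label{sec:arcs}

Here we use the absence of square differences in the integers. For odd squarefree
$q$, put
\[
 T_q(h)=\prod_{p\mid q}\Bigl(\frac{2p}{p-1}1_\square(h\bmod p)-1\Bigr).
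\]
All frequencies of $T_q$ have denominator exactly $q$. Its Fourier coefficients are
at most $\prod_{p\mid q}\min(1,(\sqrt p-1)^{-1})$ in absolute value, and hence at
most $q^{-1/3}$ if $q$ is admissible.

\begin{lemma}\label{lem:arcs}
Let $M\le n^{1/100}$ be even, and let $1\le Y\le n^{1/20}$. Suppose that $h_0+M\Z_p$
consists of nonzero squares for every $p\mid M$. Let $B,B'$ be sets of $O(n)$
integers such that every difference $a'-a$, with $a\in B$ and $a'\in B'$, lies in
$(0,n]$, is congruent to $h_0$ modulo $M$, and is not a square. Then
\[
 \sum_{a\in B}\sum_{a'\in B'}\sum_{\substack{q\le Y\\(q,M)=1}}\mu(q)^2T_q(a'-a)
 \ll M^2n^2Y^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $k\ge1$ be the number of solutions of $m^2\equiv h_0\pmod M$, and put
\[
 u(m)=1_{m^2\equiv h_0\,(M)}\sum_{\substack{r\le Y\\(r,M)=1}}\frac{\mu(r)}{\varphi(r)}c_r(m),
 \qquad
 \tilde u(h)=k\,1_{h\equiv h_0\,(M)}\sum_{\substack{q\le Y\\(q,M)=1}}\mu(q)^2T_q(h).
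\]
These are trigonometric polynomials whose frequencies have denominators at most
$MY$. The absolute values of their coefficients sum to at most $MY$ and $MY^2$
respectively. Set
\[
 S(\alpha)=\sum_{1\le m\le\sqrt n}2m\,u(m)e(\alpha m^2),\qquad
 \tilde S(\alpha)=\sum_{1\le h\le n}\tilde u(h)e(\alpha h).
\]
The frequencies of $S$ are squares, so none of them is a difference $a'-a$. By
Parseval's identity it is therefore enough to prove that
$S(\alpha)-\tilde S(\alpha)\ll M^2nY^{-1/3}$ for all $\alpha$. Write
$\alpha=a/q+\xi$ with $(a,q)=1$, $q\le n^{3/4}$ and $|\xi|\le q^{-1}n^{-3/4}$.

Suppose that $q>n^{1/4}$. Weyl's inequality and partial summation give
$S(\alpha)\ll MYn^{7/8+o(1)}$. Also $\alpha$ is at distance at least $1/(2qMY)$ from
every fraction with denominator at most $MY$, so $\tilde S(\alpha)\ll M^2Y^3n^{3/4}$.
Both bounds are acceptable.

Suppose that $q\le n^{1/4}$. Let $C$ and $\tilde C$ be the mean values of the
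periodic functions $u(m)e(am^2/q)$ and $\tilde u(h)e(ah/q)$. Partial summation,
applied to each frequency of $u$ and $\tilde u$, gives
\[
 S(\alpha)-\tilde S(\alpha)=(C-\tilde C)\int_0^ne(\xi t)\,dt+O(M^2Y^3n^{3/4}).
\]
By the Chinese remainder theorem, each of $C,\tilde C$ is the product of a factor
from the primes dividing $M$ and a factor from the other primes. For $p\mid M$, the
valuation is constant on $h_0+M\Z_p$, so squaring maps Haar measure on the preimage
of this class to a multiple of Haar measure on the class. Hence the first factors
are equal, and they are at most $1$ in absolute value.

Let $q'$ be the largest divisor of $q$ coprime to $M$. Only the terms with $r\mid q'$
contribute to the second factor of $C$. If $q'\le Y$, these terms sum to
$(q'/\varphi(q'))1_{(m,q')=1}$. Both second factors are then the same Fourier
coefficient of the uniform measure on the unit squares modulo $q'$, and
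$C=\tilde C$. If $q'>Y$, then $\tilde C=0$, while the bound for quadratic Gauss sums
gives $|C|\le\tau(q')q'^{-1/2}\ll Y^{-1/3}$.
\end{proof}

\section{Finishing the argument}\label{sec:finish}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
Fix $0<c<c_0$ and $\beta'\in(\beta,\beta_1)$, and let $T$ be given by Corollary
\ref{cor:cover}. We also fix a sufficiently small $\eps>0$ and a sufficiently large
$L\ge2$. The constants in exponents $O(\eps)$ depend only on $c$ and $c_0$. Suppose
that $N$ is large and that $A\subseteq[N]$ has no nonzero square difference, with
$|A|\ge N^{1-c}$. We derive a contradiction.

A box is divided into cells of depth $y\in\Z_{\ge0}^\cS$ by cutting its interval into
$4^{y_\infty}$ equal parts and multiplying its modulus by $\prod_pp^{2y_p}$. These
cells are boxes, and after rescaling they correspond to the cells of $X_\cS$. Choose
an integer depth $T_1$ with $W:=W_{T_1}\asymp N^\eps$, and call the cells of depth
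$T_1$ in a box its \emph{tiles}. Let $\delta(R)$ denote the density of $A$ in $R$.

\medskip\noindent\emph{Step 1: making the tiles regular.}
For boxes $R$ in $(0,N]$ with $|R|\ge W$, put
\[
 \Phi(R)=|R|^\beta\,\E_t\,\delta(t)^K,
\]
where $t$ runs over the tiles of $R$. Choose a box $I$ at which $\Phi$ is at least
half its supremum, and let $n=|I|$. We have $\Phi(I)\le2^Kn^\beta$ and
$\Phi([N])\ge N^{\beta-cK}$, so $n\gg N^{1-c/c_0}$. Thus $W=n^{O(\eps)}$. Moreover,
$\Theta:=(\E_t\delta(t)^K)^{1/K}\ge n^{-c_0}$, where from now on $t$ denotes a tile of
$I$. Since the modulus of $I$ is a square, we may rescale and assume that it is $1$.

By dyadic pigeonholing there is $\theta_0\ge\Theta/4$ such that the set $E_0$ of tiles
with $\theta_0\le\delta(t)<2\theta_0$ has proportion $\sigma$, where
$\sigma\theta_0^K\gg\Theta^K/\log n$. For a cell $C$ of depth at most $T_1$ and a set
$E$ of tiles, let $\sigma(E,C)$ be the proportion of the tiles contained in $C$ that
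belong to $E$. The tiles of the box $C$ refine those of $I$. Convexity and
$\Phi(C)\le2\Phi(I)$ therefore give
\begin{equation}\label{eq:spread}
 \sigma(E_0,C)\ll\sigma W(C)^\beta\log n.
\end{equation}

For rough $r\le n^{1/10}$ and $b$ modulo $r^2$, let $t_{r,b}=t\cap(b+r^2\Z)$. These are
the tiles of the box $I\cap(b+r^2\Z)$, so
$\E_t\delta(t_{r,b})^K\le2r^{2\beta}\Theta^K$. Form $A'$ by deleting from $A$ every
$t_{r,b}$ with $\delta(t_{r,b})>\theta_0g(r)\log n$. The density in $I$ of the deleted
points is at most
\[
 \sum_r2r^{2\beta}\Theta^K\bigl(\theta_0g(r)\log n\bigr)^{1-K}
 \ll\sigma\theta_0(\log n)^{2-K},
\]
because $\sum_rr^{2\beta}g(r)^{1-K}$ converges by \eqref{eq:params}. So $A'$ has
average density at least $\theta_0/2$ on the tiles of $E_0$.

For rough $r\le Q=n^{1/20}$ and $0\le b<r^2$, put
\[
 B_t^{r,b}=\{a\in\Z:b+r^2a\in A'\cap t\}.
\]
This set lies in a box of size $n/(Wr^2)\ge n^{0.85}$, and it is
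$(\theta_0g(r)\log n)$-regular. Indeed, a class modulo $r^2d$ is a union of classes
modulo $(rd)^2$. For a nonempty set $E$ of tiles, let $F[E,r,b]$ be the average over
$t\in E$ of the lifts of $B_t^{r,b}$. Proposition \ref{prop:lift} applies to such
averages by the triangle inequality. In particular,
\begin{equation}\label{eq:upper}
 \|F[E,r,b]\|\le n^{o(1)}\theta_0g(r).
\end{equation}

\medskip\noindent\emph{Step 2: maximizing the norm.}
Put $g_*(r)=g(r)r^{10^{-6}}$. Choose a rough $r\le Q$, a residue $b$, a cell $C$ of
depth at most $T_1$, and a nonempty set $E\subseteq E_0$ of tiles in $C$, so as to
maximize
\[
 \Bigl(\frac{\|F[E,r,b]\|}{g_*(r)}\Bigr)^L\sigma(E,C)\,W(C)^{-\beta'}.
\]
Write $F=F[E,r,b]$. The choice $r=1$, $C=I$, $E=E_0$ shows that the maximum is at
least $(\theta_0/2)^L\sigma$. Comparing this with \eqref{eq:spread} and
\eqref{eq:upper}, we find that
\begin{equation}\label{eq:cheap}
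 r=n^{o(1)},\qquad W(C)=n^{o(1)},\qquad\|F\|\ge n^{-o(1)}\theta_0.
\end{equation}
It is important that this holds however large the constant $L$ is. In particular,
the $W_T$ subcells of $C$ of relative depth $T$ are unions of tiles. We call them
the \emph{children} of $C$.

Let $C'$ be a subcell of $C$ of relative depth $y\le T$. Let $E'\subseteq E$ be a
nonempty set of tiles in $C'$, and put $\alpha=|E'|/|E|$. Then
$\sigma(E',C')=\alpha W_y\,\sigma(E,C)$. By maximality, for rough $d\le Q/r$ and all
$b'$,
\begin{equation}\label{eq:max}
 \|F[E',rd,b']\|\le g_*(d)\bigl(W_y^{\beta'-1}/\alpha\bigr)^{1/L}\|F\|.
\end{equation}

\medskip\noindent\emph{Step 3: finding two children.}
For a child $u$, let $E_u$ be the set of tiles of $E$ in $u$, and put
$\alpha_u=|E_u|/|E|$. If $\alpha_u>0$, put $F^u=F[E_u,r,b]$. Then
$F=\sum_u\alpha_uF^u$, and \eqref{eq:max} with $C'=C$ gives
$\|F^u\|\le\alpha_u^{-1/L}\|F\|$. Call $u$ \emph{good} if $\alpha_u\ge1/(100W_T)$.

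Let $\psi$ be a linear functional with $\psi(F)=1$ and $|\psi(G)|\le\|G\|/\|F\|$ for
all $G$. Since $\sum_u\alpha_u^{1-1/L}\le W_T^{1/L}$, we have
\[
 \alpha_u\psi(F^u)\ge1-\sum_{u'\ne u}\alpha_{u'}^{1-1/L}\ge\alpha_u-(W_T^{1/L}-1).
\]
For good $u$, it follows that $\|F+F^u\|\ge(2-O_T(1/L))\|F\|$ and
$\|F^u\|\le(1+O_T(1/L))\|F\|$. By \eqref{eq:convex}, if $L$ is large enough, then
every good child satisfies
\begin{equation}\label{eq:close}
 \|F^u-F\|\le10^{-3}\|F\|,\qquad\alpha_u^{-1/L}\le1.005.
\end{equation}

We claim that there are good children $u\prec u'$. If not, Corollary
\ref{cor:cover} covers the good children by subcells $C_j$ of relative depths $y_j$,
with $\sum_jW_{y_j}^{\beta'-1}\le1/4$. Assign each tile of $E$ in a good child to one
$C_j$ containing it, and let $\alpha_j$ be the proportion of $E$ assigned to $C_j$.
The unassigned tiles have proportion $\alpha_*\le1/100$. The triangle inequality and
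\eqref{eq:max} give
\begin{align*}
 1&\le\sum_j\alpha_j^{1-1/L}\bigl(W_{y_j}^{\beta'-1}\bigr)^{1/L}+\alpha_*^{1-1/L}\\
 &\le\Bigl(1-\frac1L\Bigr)(1-\alpha_*)+\frac1{4L}+\alpha_*+\frac{2\sqrt{\alpha_*}}L<1.
\end{align*}
The second line uses the weighted arithmetic--geometric mean inequality, with
$\alpha_*^{1-1/L}$ written as $\alpha_*^{1-2/L}(\sqrt{\alpha_*})^{2/L}$. This
contradiction proves the claim.

\medskip\noindent\emph{Step 4: a lower bound for $\tilde\Lambda$.}
Let $Q_1=n^\eps$. Put $G_{v_1}=F^u$ and $G_{v_2}=F^{u'}$. For the other $70$ indices,
let $G_v$ be the part of $F$ with denominators at most $Q_1$. By \eqref{eq:close},
Proposition \ref{prop:lift} and \eqref{eq:cheap}, we have
$\|G_v-F\|\le10^{-3}\|F\|$ for all $v$. Hence \eqref{eq:holder} gives
\[
 \Lambda((G_v))\ge(2-1.001^{72})\|F\|^{72}\ge0.9\|F\|^{72}.
\]

To apply Corollary \ref{cor:compare}, we must bound $G_v|_{d,x}$. Suppose first that
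$d\le Q_1^{1/2}$, and let $E'\in\{E,E_u,E_{u'}\}$ be the set of tiles defining $G_v$.
By \eqref{eq:mobius}, a lift satisfies
\begin{equation}\label{eq:fiber}
 \sum_{k\mid d}F_{kq}|_{d,x}=F_q^{d,x}\qquad((q,d)=1).
\end{equation}
Split the class $x$ modulo $d$ into $d$ classes $x'$ modulo $d^2$, and note that
$c_q(z-x'-d^2a)=c_q(d^{-2}(z-x')-a)$. We see that, in denominators up to
$Q_1^{1/2}$, the function $G_v|_{d,x}$ agrees with an average of functions
$F[E',rd,b']$, each of which has been averaged over the coordinates dividing $d$ and
composed with a map $z\mapsto d^{-2}(z-x')$ in the other coordinates. These
operations do not increase the norm. By Proposition \ref{prop:lift}, the larger
denominators on either side contribute at most
$n^{o(1)}\theta_0g(d)Q_1^{-\eta/2}$ to the norm. Now \eqref{eq:cheap},
\eqref{eq:max} and \eqref{eq:close} give
\[
 \bigl\|G_v|_{d,x}\bigr\|\le1.01\,g_*(d)\|F\|\qquad(d\le Q_1^{1/2}).
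\]
For larger $d$ we use the bound $n^{o(1)}3^{\omega(d)}g(d)\|F\|$, which follows from
Proposition \ref{prop:lift} and \eqref{eq:cheap}. Since $\gamma\le1/147$, we have
$\cE(p)g_*(p)^{72}\le2^{-35}p^{-1.01}$. Corollary \ref{cor:compare} now yields
\[
 \frac{|\Lambda((G_v))-\tilde\Lambda((G_v))|}{\|F\|^{72}}
 \le1.01^{72}\sum_{d>1}\frac{2^{-35}}{d^{1.01}}
 +n^{o(1)}\sum_{d>Q_1^{1/2}}\frac{3^{72\omega(d)}}{d^{1.01}}\le0.1.
\]
We conclude that
\begin{equation}\label{eq:lower}
 \tilde\Lambda((G_v))\ge0.8\|F\|^{72}\ge n^{-o(1)}\theta_0^{72}.
\end{equation}

\medskip\noindent\emph{Step 5: an upper bound for $\tilde\Lambda$.}
The mass of $\tilde\nu_p$ is within $\cE(p)$ of $1$. Normalizing these measures
therefore changes $\tilde\Lambda$ by a bounded factor. After normalization,
$(x_{v_1},x_{v_2})$ is uniform on the pairs with difference in $\square$, since the
affine maps act transitively on those pairs.

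By linearity we may replace $G_{v_1},G_{v_2}$ by the lifts $G,G'$ of $B=B_t^{r,b}$
and $B'=B_{t'}^{r,b}$, for single tiles $t\subseteq u$ and $t'\subseteq u'$. Expand
the other $70$ functions according to their denominators. There are at most
$Q_1^{70}$ terms, and by \eqref{eq:sup} the product of the $70$ components in each
is at most $n^{O(\eps)}\theta_0^{70}$. Fix a term, let $d\le Q_1^{70}$ be the least
common multiple of its denominators, and condition on all coordinates at the primes
dividing $d$. What remains to be estimated is
\begin{equation}\label{eq:pair}
 \E_{z,z'\in\X}\,G|_{d,x}(z)\,G'|_{d,x'}(z')\sum_{(q,d)=1}T_q(z'-z),
\end{equation}
where $x'-x$ is a nonzero square modulo every prime factor of $d$, and $q$ runs over
the admissible integers with no prime factor above $Q$.

The term $T_q$ involves only the components of denominator $q$. For $q\le Q/d$,
\eqref{eq:fiber} shows that it contributes
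\[
 \Bigl(\frac{dWr^2}n\Bigr)^2
 \sum_{\substack{a\in B\\a\equiv x\,(d)}}\ \sum_{\substack{a'\in B'\\a'\equiv x'\,(d)}}T_q(a'-a).
\]
Let $M$ be $d$ times the modulus of a tile, so that $M=n^{O(\eps)}$ and every small
prime divides $M$. The differences $a'-a$ lie in one class modulo $M$. Since
$u\prec u'$ and $r$ is rough, they are positive, and this class consists of nonzero
$p$-adic squares for every $p\mid M$. None of them is a square, because
$r^2(a'-a)\in A-A$. By Lemma \ref{lem:arcs}, the terms with $q\le Q/d$ contribute
$\ll n^{O(\eps)}Q^{-1/3}$ to \eqref{eq:pair}.

By Parseval's identity, the terms with $q>Q/d$ contribute at most
$(Q/d)^{-1/3}\|G|_{d,x}\|_2\|G'|_{d,x'}\|_2$. The large sieve \cite[Chapter 7]{IK}
gives
\[
 \bigl\|G|_{d,x}\bigr\|_2^2\le d\|G\|_2^2
 \ll d\Bigl(\frac{Wr^2}n\Bigr)^2(n+Q^2)|B|\ll n^{O(\eps)},
\]
and the same bound holds for $G'$. Altogether,
\[
 |\tilde\Lambda((G_v))|\ll\theta_0^{70}\,n^{-1/60+O(\eps)}.
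\]
With \eqref{eq:lower}, this gives $\theta_0^2\ll n^{-1/60+O(\eps)}$. But
$\theta_0^2\gg n^{-2c_0}$, and $2c_0<1/252$ by \eqref{eq:params}. For small $\eps$ and
large $N$ this is a contradiction.
\end{proof}

\appendix

\section{The chessboard estimate}\label{app:chess}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
Proposition \ref{prop:measure}(i) is preserved by tensor products. In particular
$\Lambda(G,\dots,G)\ge0$. For a half $H$ of a reflection $s$, let $\phi_H$ be the
map of $\Omega$ which is the identity on $H$ and equals $s$ on $sH$. The
Cauchy--Schwarz inequality gives
\[
 \Lambda((G_v))^2\le\Lambda((G_{\phi_H(v)}))\,\Lambda((G_{\phi_{sH}(v)})).
\]
Take a finite set of functions with $\|G\|\le1$, and a tuple from this set which
maximizes $|\Lambda|$. By the last inequality, the tuple remains a maximizer after
composition with any $\phi_H$. Some composition of these maps is constant: on
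$\Z/6\Z$, folding successively onto $\{1,2,3\}$, $\{2,3,4\}$ and $\{3,4,5\}$ sends
every point to $3$. So the maximum is at most $1$, and \eqref{eq:holder} follows by
scaling.

Expanding $\|G+G'\|^{72}$ and applying \eqref{eq:holder} proves the triangle
inequality. When the left side of \eqref{eq:convex} is expanded, the terms with an
odd number of factors $G'$ cancel, and \eqref{eq:holder} bounds the remaining
$2^{72}$ terms. Affine invariance is inherited from the measures $\nu_p$. Finally,
averaging over a coordinate is an average of translations.
\end{proof}

\section{The square function inequality}\label{app:square}

\begin{proof}[Proof of \eqref{eq:square}]
Let the $\zeta_p$ be independent random variables, equal to $2$ with probability
$1/3$ and to $-1$ otherwise. Then $\E\zeta_p=0$, and $\E\zeta_p^j\ge1$ for $j\ge2$.
Put $\zeta_q=\prod_{p\mid q}\zeta_p$. The mean of $F_{q_1}\cdots F_{q_{2\ell}}$
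vanishes if some prime divides exactly one $q_i$. Comparing term by term, we obtain
\[
 \E_zF(z)^{2\ell}\le\E_z\E_\zeta\Bigl(\sum_q\zeta_q|F_q(z)|\Bigr)^{2\ell}.
\]
The inner sum is a multilinear polynomial in the $\zeta_p$ of degree at most
$k=\max_{q\le Q}\omega(q)=o(\log n)$. By the hypercontractive inequality
\cite[Chapter 10]{OD}, the $L^{2\ell}$ norm of such a polynomial is at most
$C_\ell^k$ times its $L^2$ norm. The latter is at most
$2^{k/2}(\sum_qF_q(z)^2)^{1/2}$, and \eqref{eq:square} follows.
\end{proof}

\end{document}
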